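\documentclass[12pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\let\p\partial
\let\la\lambda
\let\om\omega
\let\ep\varepsilon
\let\ge\geqslant
\let\le\leqslant
\def\phi{\varphi}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\res}{\operatorname{res}}
\newcounter{rem}
\newcommand{\rem}{\addtocounter{rem}{1}\textbf{Remark \therem.} }

\begin{document}

\begin{center}
{\Large\bf Integrable scalar evolution equations\\[1mm] of arbitrary order}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}[c]{125mm}
\small ABSTRACT. Every equation $u_t=F(x,u,u_x,\dots)$ of order at least two with symmetries of arbitrarily high order is shown to be linearizable or to belong to the hierarchy of an equation of third or fifth order. No polynomiality, homogeneity or Hamiltonian structure is assumed. For $x$-independent hierarchies with constant separant the second possibility always occurs. This proves the conjecture that such hierarchies start at order 2, 3 or 5.
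\end{minipage}
\end{center}

\section{Introduction.}

The subject of this paper is the class of scalar evolution equations
\begin{equation}\label{eq}
u_t=F(x,u,u_1,\dots,u_n),\qquad u_i=\frac{\p^iu}{\p x^i},\qquad n\ge2 .
\end{equation}
A symmetry of order $m$ is a function $G(x,u,\dots,u_m)$ for which the flow $u_\tau=G$ commutes with (\ref{eq}). The equation is called {\it integrable} if it has symmetries of arbitrarily high order. All functions are complex analytic and all statements are local.

Integrable equations have been listed for small $n$. The case $n=2$ was settled by Svinolupov \cite{sv}. Equations with constant separant,
\begin{equation}\label{sep}
u_t=u_n+F(u,u_1,\dots,u_{n-1}),
\end{equation}
are classified for $n=2,3,5$ (see \cite{mss,ms}), and Hamiltonian equations $u_t=D_x\,\delta H/\delta u$ for $n=3,5$ \cite{ms3,ms5}. Lists of this kind describe all hierarchies only if the order at which a hierarchy can start is bounded. Such a bound is known for homogeneous equations.

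\begin{theorem}[Sanders and Wang \cite{sw1,sw2}]
An integrable equation {\rm(\ref{sep})} that is homogeneous, with a non-negative weight of $u$, has a symmetry of order $2$, $3$ or $5$.
\end{theorem}

The conjecture that no restriction on the right hand side is needed is recorded by Meshkov and Sokolov \cite{ms,ms5}, who state the completeness of their lists conditionally on it; see also \cite{hs}. Chen \cite{chen} removed homogeneity when $F$ in (\ref{sep}) is a power series without constant and linear terms, but left open the existence of a hierarchy with orders $7,13,19,\dots$ Bilge and Mizrahi \cite{bm} found the leading parts of certain integrable equations with non-constant separant for $n\le15$.

In this paper we treat the whole class (\ref{eq}). Let $y$ and $w$ be the potentials of the first two canonical densities (Section 2):
$$
D_xy=\rho_{-1}=\Big(\frac{\p F}{\p u_n}\Big)^{-1/n},\qquad D_xw=\rho_0 .
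$$
We call (\ref{eq}) {\it linearizable} if there is a function $v(y,w,x,u,\dots,u_k)$, not a function of $y$ alone, which in the independent variables $y,t$ satisfies
\begin{equation}\label{lin}
v_t=\p_y^nv+a_{n-1}(y)\,\p_y^{n-1}v+\dots+a_0(y)\,v+g(y)
\end{equation}
by virtue of (\ref{eq}). The Cole--Hopf substitution is an example.

We prove that {\it an integrable equation {\rm(\ref{eq})} is linearizable, or has commuting symmetries of all odd orders, as KdV does, or has commuting symmetries of all orders prime to $6$, as the Sawada--Kotera equation does} (Theorem \ref{main}). For $x$-independent hierarchies of the form (\ref{sep}) one of the last two statements holds even in the linearizable case (Theorem \ref{conj}). This proves the conjecture for (\ref{sep}). In the full class (\ref{eq}) the linearizable alternative cannot be dropped (Remark 2).

The proof of Theorem 1 expands the equation at $u=0$ and uses Beukers' description \cite{b} of the common factors of the polynomials
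\begin{equation}\label{Pm}
P_m=\sum_i\la_i^m-\Big(\sum_i\la_i\Big)^m .
\end{equation}
A general equation has no such expansion. We study instead the interaction of two and three high-frequency waves on an arbitrary background. The interaction coefficients can have only a few simple poles. Either one of their residues is a generating series of local symmetries of the required orders, or the interaction can be removed by a substitution.

The role of the polynomials (\ref{Pm}) is taken from \cite{sw1}, and the use of the Skolem--Mahler--Lech theorem from \cite{bsw}. The principle that integrability suppresses resonant interactions goes back to Zakharov and Schulman \cite{zs}; see also \cite{mn}. The residues we take imitate the commutators of vertex operators \cite{lw}. The proof uses neither Theorem 1 nor computer calculations.

\section{Preliminaries.}

\subsection{Canonical densities.}
Let $\F$ be the field of meromorphic functions of finitely many of the variables $x,u,u_1,\dots$ on a fixed product of discs. We shrink this domain finitely many times without further notice. We write $D=D_x$. The evolutionary derivation with $D_Gu=G$ is denoted by $D_G$, the Fr\'echet derivative of $G$ by $G_*$, and $D_t=D_F$.

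Two standard facts will be used. A function belongs to $\operatorname{Im}D$ iff its variational derivative vanishes \cite{olv}. An integrable equation has a formal symmetry \cite{mss,hs}, that is, a series $L=(\p F/\p u_n)^{1/n}D+l_0+l_1D^{-1}+\cdots$ such that
\begin{equation}\label{L}
D_t(L)=[F_*,L],
\end{equation}
and every pseudo-differential solution of (\ref{L}) is a series in $L$ with constant coefficients. If $F$ and the symmetries do not depend on $x$, we choose $L$ independent of $x$.

It is convenient to turn $L$ into a spectral parameter (cf.\ \cite{cll}). Vector fields act on forms by Lie derivatives. The contact form $\vartheta=du-u_1dx$ satisfies $D_G\vartheta=G_*\vartheta$. On the expressions $Q\vartheta$, where $Q$ is a pseudo-differential series, define the operator
$$
\la(Q\vartheta)=QL\vartheta .
$$
It commutes with multiplication by functions and with $D$, and (\ref{L}) says that it commutes with $D_t$. Each $Q\vartheta$ can be written uniquely as $g\vartheta$ with $g\in\F((\la^{-1}))$. In particular,
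$$
D\vartheta=\rho\,\vartheta,\qquad D_G\vartheta=\theta_G\,\vartheta,\qquad \rho=\rho_{-1}\la+\rho_0+\rho_1\la^{-1}+\cdots .
$$
The $\rho_i$ are the canonical densities. The symbol $O(\la^k)$ stands for a series of degree at most $k$.

If $G$ is a symmetry, then $[D_G,\la]$ commutes with functions, $D$ and $D_t$. Hence it is a series $\kappa_G(\la)$ with constant coefficients. We let $D_G$ act on $\F((\la^{-1}))$ with $D_G\la=\kappa_G$. Then $\kappa_F=0$ and
\begin{equation}\label{laws}
D_G\rho=D\theta_G,\qquad D_G\theta_F=D_t\theta_G .
\end{equation}
The degree $k$ of $\kappa_G$ is at most 1. Indeed, suppose $k\ge2$. By the first identity, the coefficients of $\theta_G$ in degrees above $k$ are constant, and so are those of $\theta_F=\la^n+\cdots$ in degrees above 1. The left side of the second identity then has degree $n-1+k$, while the right side has degree at most $k$.

Consequently the symmetries with $\kappa_G=O(\la^{-n})$ form a subspace of finite codimension, and their orders are unbounded. For these symmetries (\ref{laws}) holds separately for the coefficients of $\la^1$ and $\la^0$.

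\subsection{Reciprocal transformation.}
We introduce $y$ and $w$ with $Dy=\rho_{-1}$ and $Dw=\rho_0$. If $\rho_{-1}\in\operatorname{Im}D$, we take $y\in\F$. If $\rho_0\in\CC\rho_{-1}+\operatorname{Im}D$, we take $w\in\CC y+\F$. Otherwise the potential is a {\it new variable}. Let $\K$ be the field of meromorphic functions of the old and new variables. For $\kappa_G=O(\la^{-n})$ we define $D_G$ on a new variable as the corresponding coefficient of $\theta_G$. By (\ref{laws}) this extension commutes with $D$ and $D_t$. The total derivatives with respect to $y$ and $t$ after the change $(x,t)\to(y,t)$ are
$$
\p=\rho_{-1}^{-1}D,\qquad T=D_t-D_t(y)\,\p .
$$
Let $\Omega$ be the space of contact forms over $\K$, that is, of 1-forms vanishing on $D$.

\begin{lemma}\label{free}
There is a form $\psi$ such that $\psi,\p\psi,\p^2\psi,\dots$ is a basis of $\Omega$ and $\p\psi=(\la+O(\la^{-1}))\psi$. The kernel of $\p$ in $\K$ is $\CC$.
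\end{lemma}

{\bf Proof.} The $\K[D]$-module $\Omega$ is generated by $\vartheta$ and one form $\eta_i$ for each new variable. Integrating by parts, we may assume that $D\eta_i=\gamma_i\vartheta$, where $\gamma_i$ is the variational derivative of the corresponding density. The $\gamma_i$ are linearly independent over $\CC$. With one new variable, $\eta_1$ generates $\Omega$. With two, $\gamma_2\eta_1-\gamma_1\eta_2$ does, because its derivative is $D(\gamma_2)\eta_1-D(\gamma_1)\eta_2$ and the Wronskian is not zero. Since $\Omega$ is infinite-dimensional, the derivatives of a generator form a basis. In particular, $\p f=0$ implies $df=0$.

The form $\vartheta$ is a differential operator applied to the generator, so the generator equals $he^{-w}\vartheta$ with $h\in\K((\la^{-1}))$. Division by the leading coefficient of $h$ gives $\psi$. $\square$

From now on forms are taken modulo $dy$, and a 1-form is identified with the contact form congruent to it. We use the symbols $f_*,L,\rho,\theta$ with reference to $\psi$ instead of $\vartheta$:
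$$
df=f_*\psi,\qquad \la\psi=L\psi,\qquad \p\psi=\rho(\la)\psi,\qquad \rho=\la+O(\la^{-1}).
$$
A {\it flow} is a vector field $Z$ with $Zy=0$ and $[Z,\p]=0$. Equivalently, it is a $\K[\p]$-linear map $\om\mapsto\om(Z)$ from $\Omega$ to $\K$. We write
$$
Z\psi=A_Z\psi=\theta_Z(\la)\psi,\qquad A_Z\in\K[\p].
$$
The description of the solutions of (\ref{L}) remains valid over $\K$, since its proof uses only $\ker\p=\CC$. Thus flows commuting with $T$ satisfy $[Z,\la]=\kappa_Z\in\CC((\la^{-1}))$ and
\begin{equation}\label{laws2}
Z\rho=\p\theta_Z,\qquad \theta_{[Z,Z']}=Z\theta_{Z'}-Z'\theta_Z .
\end{equation}
If $\kappa_Z=O(\la^{-1})$, the first identity gives
\begin{equation}\label{pZ}
\theta_Z=p_Z(\la)+O(\la^{-1}),\qquad A_Z=p_Z(L)+O(\p^{-1}),\qquad p_Z\in\CC[\la].
\end{equation}
We call $\deg p_Z$ the {\it order} of $Z$. The polynomial $p_T$ is monic of degree $n$. Denote by $\HH$ the space of flows that commute with $T$ and with $\la$. It contains $T$.

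\begin{lemma}\label{unb}
The space $\HH$ contains flows of arbitrarily high order.
\end{lemma}

{\bf Proof.} Let $\mathfrak s$ be the Lie algebra of flows that commute with $T$ and have $\kappa_Z=O(\la^{-1})$. For a symmetry $G$ of order $m\ge2$ with $\kappa_G=O(\la^{-n})$, it contains the flow $D_G-D_G(y)\p$ of order $m$. It is therefore enough to show that the homomorphism $Z\mapsto\kappa_Z\,d/d\la$ has rank at most one on $\mathfrak s$.

The flows with $p_Z=0$ have a finite-dimensional image. Indeed, for them $A_Z=0$, and $[Z,T]\psi=0$ gives $Z(A_T)=0$. If $da\ne0$ for some coefficient $a$ of $A_T$, then $\psi(Z)$ solves the linear ordinary differential equation $a_*(\psi(Z))=0$. Otherwise $A_T$ is a formal symmetry, so $\theta_T$ has constant coefficients, and $Z\theta_T=T\theta_Z=0$ gives $\kappa_Z=0$.

By (\ref{laws2}) the flows of order at most $m$ form a subalgebra of $\mathfrak s$. Its image is then a finite-dimensional algebra of vector fields $O(\la^{-1})\,d/d\la$. Such an algebra has dimension at most one, because the bracket of two elements of different degrees is non-zero and has lower degree than both. Since $m$ is arbitrary, the lemma follows. $\square$

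The flow $\p/\p w$ belongs to $\HH$ if $w$ is a new variable, and so does $\p-\p/\p y$ if $y$ is a new variable. Suppose that $K\in\HH$ has order $k\ge2$ and commutes with these flows. Then $K$ preserves $\F$ and acts there as
\begin{equation}\label{back}
K=D_G+K(x)D,\qquad G=\vartheta(K)\in\F .
\end{equation}
Hence $G$ is a symmetry of (\ref{eq}) of order $k$. Commuting flows give commuting symmetries.

\subsection{Multi-wave expansions.}
For $I\subset\{1,2,3\}$ let $R_I$ be the ring of series $\sum_{k\le k_0}g_k$, where $g_k\in\K\otimes\CC(\la_i,\,i\in I)$ is homogeneous of degree $k$. Introduce commuting symbols $\psi_i$ with
$$
\psi_i^2=0,\qquad \p\psi_i=\rho(\la_i)\psi_i,\qquad Z\psi_i=\theta_Z(\la_i)\psi_i\quad (Z\in\HH),
$$
and put $\psi_I=\prod_{i\in I}\psi_i$. Let $|I|\ge2$ and let $Z\in\HH$ have order $m\ge2$. The leading part of $Z-A_Z$ on $R_I\psi_I$ is, up to a constant, multiplication by the polynomial $P_m(\la_i,\,i\in I)\ne0$. So $Z-A_Z$ is invertible there.

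By a {\it substitution} we mean a map
$$
\Phi(f)=\sum_If_{[I]},\qquad f_{[\varnothing]}=f,\quad f_{[I]}\in R_I\psi_I,\quad \Phi(y)=y,
$$
obtained by giving nilpotent increments to the arguments of $f\in\K$ and applying Taylor's formula.

\begin{lemma}\label{waves}
There is a unique substitution with $f_{[i]}=f_*\psi_i$ that commutes with $\p$ and $T$. It commutes with all $Z\in\HH$.
\end{lemma}

{\bf Proof.} The components $f_{[i]}$ commute with $\p$ and $\HH$. Let $|I|\ge2$, and suppose the components for proper subsets of $I$ have been constructed. Two choices of $f_{[I]}$ differ by $\ell(df)$, where $\ell:\Omega\to R_I\psi_I$ is $\K$-linear. For any choice the defect $(\p f)_{[I]}-\p f_{[I]}$ is also linear in $df$, and $\ell$ changes it by $\ell\p-\p\ell$. By Lemma \ref{free} we can remove this defect by defining $\ell(\p^k\psi)$ recursively, with $\ell(\psi)$ arbitrary.

After that, the defect $(Zf)_{[I]}-Zf_{[I]}$ commutes with $\p$, so it equals $f_*\xi_Z$ for some $\xi_Z\in R_I\psi_I$. Adding $\xi$ to $\ell(\psi)$ adds $(A_Z-Z)\xi$ to $\xi_Z$. Thus exactly one choice gives $\xi_T=0$. For this choice the defect of $Z$ commutes with $T$. Hence $(T-A_T)\xi_Z=0$, and $\xi_Z=0$. $\square$

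We fix this substitution. By uniqueness it is symmetric in the indices. For a form $\om=\sum g\,df$ and $i\notin J$ put
$$
\om_i=\sum g\,f_{[i]},\qquad \om_{[i;J]}=\sum\sum_{J'\subset J}g_{[J']}\,f_{[I\setminus J']},\qquad I=J\cup\{i\}.
$$
These expressions do not depend on the presentation of $\om$, by the chain rule, and they commute with $\p$ and $\HH$. Applying them to $df=f_*\psi$ and $Z\psi=A_Z\psi$, we get
\begin{equation}\label{dots}
f_{[I]}=f_*\psi_{[i;J]}+\cdots,\qquad (Z-A_Z)\psi_{[i;J]}=\cdots,
\end{equation}
where the dots are finite sums of products of components with smaller index sets.

Let $\Phi_I$ be the part of $\Phi$ with indices in $I$, and let $I$ be a disjoint union of non-empty sets $J$ and $J'$. Extend $\Phi_{J'}$ to $R_J$ coefficientwise, and to the symbols $\psi_j$, $j\in J$, by
\begin{equation}\label{ext}
\Phi_{J'}(\psi_j)=\psi_j\exp\p^{-1}\big(\Phi_{J'}\rho(\la_j)-\rho(\la_j)\big)=\psi_j\big(1+O(\la_j^{-1})\big).
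\end{equation}
Here $\p^{-1}$ is applied to each coefficient of the series in $\la_j$. It exists because $\p$ is invertible on $R_{J''}\psi_{J''}$ for $J''\ne\varnothing$. By (\ref{laws2}) the extension commutes with $\p$ and $\HH$.

\begin{lemma}\label{scale}
If every homogeneous component of $\Phi_I(f)$ is expanded in decreasing degrees of the variables $\la_j$, $j\in J$, the result is $\Phi_{J'}(\Phi_J(f))$.
\end{lemma}

{\bf Proof.} Both sides are sums of terms of some degree $k$ in these variables and some total degree $l$. On the first side $l$ is bounded above, and so is $k$ for each $l$. On the second side the roles of $k$ and $l$ are exchanged. These conditions define two rings, and both contain the ring of series in which $k$ and $l$ are bounded above.

For $I'\subset I$ with $|I'|\ge2$, the operator $T-A_T$ on multiples of $\psi_{I'}$ contains multiplication by
$$
P_n(\la_i,\,i\in I'\cap J),\qquad -n\la_j^{n-1}\sum_{i\in I'\cap J'}\la_i,\qquad P_n(\la_i,\,i\in I')
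$$
in the cases $|I'\cap J|=2$, $I'\cap J=\{j\}$ and $I'\cap J=\varnothing$, respectively. In every other term of the operator neither $k$ nor $l$ is greater, and one of them is smaller. So $T-A_T$ is invertible over the smallest ring and injective over the other two. The construction of Lemma \ref{waves} can therefore be carried out over the smallest ring, and by uniqueness both sides coincide with its result. $\square$

Call a form {\it normal} if it equals $\la^k(1+O(\la^{-1}))\psi$ for some $k$. For a normal form $\om$ and $J\ne\varnothing$, Lemma \ref{scale} and (\ref{ext}) show that, in each homogeneous component,
\begin{equation}\label{decay}
\frac{\om_{[i;J]}}{\om_i\prod_{j\in J}\om_j}\to0\qquad\text{as }\ \la_i\to\infty .
\end{equation}
We denote by $\delta$ the $\psi_3$-component of the extended map $\Phi_{\{3\}}$. It is a derivation, and the expansion of $f_{[123]}$ at $\la_3=0$ is $\delta f_{[12]}$.

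\subsection{Resonances.}
A series is {\it regular} along a curve, or at a point, if all its homogeneous components are. Let $g$ be regular along the line $\la_2=c\la_1$, and let $\tau=c\la+\cdots$ be a series with constant coefficients. The restriction of $g$ to $\la_2=\tau(\la_1)$ is then defined by Taylor's formula. Restriction commutes with $\p$, $\HH$ and $\delta$. It vanishes iff $g/(\la_2-\tau(\la_1))$ is regular along the line. We put $\zeta=e^{2\pi i/3}$ and, in this subsection, allow half-integer powers of $\la_1$.

\begin{lemma}\label{poles}
For each $c\ne0$ there is a finite product $q_c(\la_1,\la_2)$ of factors $\la_2-\tau(\la_1)$, with $\tau=c\la+\cdots\in\CC((\la^{-1/2}))$, such that all $q_cf_{[12]}$ are regular along $\la_2=c\la_1$. Choose it with the least number $e_c$ of factors. Then:

{\rm1)} $e_c=0$ for $c\ne-1,\zeta,\zeta^2$, and $e_{-1}\le1$;

{\rm2)} the orders $m\ge2$ of the flows in $\HH$ are odd if $e_{-1}>0$, and prime to $6$ if $e_\zeta>0$;

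{\rm3)} $q_c(\la_i,\la_j)f_{[123]}$ is regular along $\la_j=c\la_i$, and $f_{[123]}$ has no poles outside such lines and the lines $\la_i=0$.
\end{lemma}

{\bf Proof.} Suppose that $\psi_{[i;J]}$ has a pole along an irreducible curve, other than a coordinate line, along which the dots in (\ref{dots}) are regular. Its highest singular component must become regular after multiplication by $P_m$. Hence $P_m$ vanishes on the curve for every order $m\ge2$ occurring in $\HH$.

The Skolem--Mahler--Lech theorem \cite{lech} states that a finite sum $\sum c_i\alpha_i^m$, with $c_i,\alpha_i\in\CC\setminus\{0\}$, which vanishes for infinitely many $m$ vanishes on an infinite arithmetic progression. If $r$ is the difference of the progression, then by Vandermonde's determinant each $\alpha_i^r$ equals another $\alpha_j^r$.

For $P_m(1,c)=0$ this gives $c=-1$ or $|c|=|1+c|=1$, that is, $c\in\{-1,\zeta,\zeta^2\}$. Substituting these values in $P_m(1,c)=0$ gives 2). In three variables, at each common zero with $\la_1\la_2\la_3\ne0$ some ratio $\la_j/\la_i$, $j\ne i$, is a root of unity. So every polar curve of $f_{[123]}$ is a line $\la_j=c\la_i$ or $\la_i=0$. The map $\delta$ preserves regularity along $\la_2=c\la_1$, and a rational function is regular along this line if all terms of its expansion at $\la_3=0$ are. Thus 3) follows once $q_c$ has been constructed.

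Let $\psi_{[1;2]}$ have a pole along $\la_2=c\la_1$. Put $z=1/\la_1$ and $s=\la_2/\la_1-c$. After multiplication by a power of $z$, the polar part $\pi$ of $\psi_{[1;2]}$ lies in
$$
\Pi=\big(\K((s))/\K[[s]]\big)[[z]]\,\psi_1\psi_2 ,
$$
and $(Z-A_Z)\pi=0$. Fix $N$, and take $Z\in\HH$ of large order $m$ with $p_Z$ monic.

Let $c=-1$. The operator $z\p$ on $\Pi$ has coefficients in the ideal $(z,s)$. Hence, up to an operator with coefficients in $(z,s)^m$, the operator $z^m(Z-A_Z)$ is multiplication by
$$
g_Z=z^m\big(p_Z(\la_1)+p_Z(\la_2)\big)=1+(s-1)^m+O(z).
$$
Some power of $s$ sends $\pi$ into $z^N\Pi$, so $g_Z\pi\in z^N\Pi$ for large $m$. As $m$ is odd, $g_Z$ is a unit times $s-s_Z(z)$, where $s_Z\in z\CC[[z]]$.

Let $c=\zeta^{\pm1}$. Now $z\p$ is invertible on $\Pi$, and the operator $\nu=zL=1+c+s+O(z)$ acts on $\Pi$. It commutes with $z$ and $s$, so $\Pi$ is a module over $\CC[[z,s,\nu-1-c]]$. By (\ref{pZ}), $g_Z\pi\in z^m\Pi$, where
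$$
g_Z=z^m\big(p_Z(\la_1)+p_Z(\la_2)-p_Z(L)\big)=1+(c+s)^m-\nu^m+O(z).
$$
This is a unit times $\nu-\nu_Z(z,s)$. At $z=s=0$ the first two derivatives of $\ln\nu_Z$ with respect to $\ln(c+s)$ are $\alpha=c^m/(1+c^m)$ and $m\alpha(1-\alpha)$, and $\alpha\ne0,1$. They determine $m$. Therefore, for two flows of different orders, $\nu_Z(0,s)-\nu_{Z'}(0,s)$ has a zero of order 1 or 2. By the Weierstrass preparation theorem, $\nu_Z-\nu_{Z'}$ is a unit times a polynomial in $s$ of that degree.

Put $e=1$ in the first case and $e=2$ in the second. For every $N$ we have found a monic polynomial in $s$ of degree $e$, with lower coefficients in $z\CC[[z]]$, that sends $\pi$ into $z^N\Pi$. Modulo $z^N$ these polynomials form a non-empty finite-dimensional affine space. An inverse limit of such spaces is non-empty, so there is a polynomial of this kind that annihilates $\pi$. Its roots lie in $z^{1/2}\CC[[z^{1/2}]]$, and by (\ref{dots}) it provides $q_c$. $\square$

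\begin{lemma}\label{wkb}
In a product of the symbols $\psi_i$, replace the $\la_i$ by series in $\la$ with constant coefficients. Let $Y\ne0$ be a multiple of this product by an element of $\K((\la^{-1/2}))$. Suppose that $\p Y=(c\la+\cdots)Y$ with a constant $c\ne0$, and that $ZY=A_ZY$ for all $Z\in\HH$. Then
$$
\p Y=\rho(\nu)Y,\qquad ZY=\theta_Z(\nu)Y
$$
for a series $\nu=c\la+\cdots$ with constant coefficients.
\end{lemma}

{\bf Proof.} Pseudo-differential series act on the multiples of $Y$. Define $\nu$ by $LY=\nu Y$. Both $Y$ and $\nu Y$ are annihilated by $T-A_T$. If $g\la^k$ were the highest term of $\nu$ with a non-constant coefficient, then $(T-A_T)(\nu Y)$ would have the non-zero leading term $-n(c\la)^{n-1}\p(g)\la^kY$. So $\nu$ has constant coefficients. It remains to write $\p$ and $A_Z$ as series in $L$. $\square$

The next lemma says that at $\la_2=\zeta^{\pm1}\la_1$ two waves merge into one. We write $f_{[12]}=\hat f(\la_1,\la_2)\psi_1\psi_2$.

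\begin{lemma}\label{fusion}
Let $c=\zeta^{\pm1}$ and $e_c>0$. Denote by a bar the restriction to a root $\la_2=\tau(\la_1)$ of $q_c$, and put $Y=\overline{q_c\psi_{[1;2]}}$. Then
\begin{equation}\label{fus}
\overline{q_cf_{[123]}}=\hat f(\nu,\la_3)\,Y\psi_3
\end{equation}
for a series $\nu=(1+c)\la_1+\cdots$ with constant coefficients. Moreover, $e_c=e_{-1}=1$.
\end{lemma}

{\bf Proof.} By the minimality of $e_c$ we have $Y\ne0$. By (\ref{dots}), $\overline{q_cf_{[12]}}=f_*Y$ and $ZY=A_ZY$. Take $\nu$ from Lemma \ref{wkb}. Multiplication by $q_c$ followed by restriction kills all products in which the indices 1 and 2 belong to different factors. Therefore
$$
f\mapsto f+f_*Y+f_{[3]}+\overline{q_cf_{[123]}}
$$
is a substitution with the symbols $Y,\psi_3$, and it commutes with $\p$ and $T$. Another such substitution is obtained from $\Phi_{\{1,3\}}$ by replacing $\la_1,\psi_1$ with $\nu,Y$. The uniqueness in Lemma \ref{waves} gives (\ref{fus}).

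The only polar lines of $f_{[123]}$ that can pass through the point $(1:c:-1)$ are $\la_2=c\la_1$ and $\la_3=-\la_1$. So $q_c(\la_1,\la_2)\,q_{-1}(\la_1,\la_3)f_{[123]}$ is regular at this point. By (\ref{fus}), $q_{-1}(\la_1,\la_3)\hat f(\nu,\la_3)$ is regular along $\la_3=-\la_1$. Since $c(1+c)=-1$, in the variables $\nu,\la_3$ this is the line $\la_3=c\nu$. Hence $e_c\le e_{-1}\le1$. $\square$

By symmetry $e_\zeta=e_{\zeta^2}$. If $e_c=1$, we write $q_c=\la_2-\tau_c(\la_1)$. The series $\tau_c$ is unique, so it contains only integer powers. If $e_c=0$, we put $\tau_c=c\la$. Let $\sigma=\tau_{-1}$.

\section{Classification}

\begin{theorem}\label{main}
For every integrable equation {\rm(\ref{eq})} at least one of the following statements holds.

{\rm(a)} The equation has pairwise commuting symmetries of all odd orders $k\ge3$, or of all orders $k\ge5$ prime to $6$.

{\rm(b)} The equation is linearizable.

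If $n$ is even, then {\rm(b)} holds.
\end{theorem}

\begin{theorem}\label{conj}
Statement {\rm(a)} holds in each of the following cases.

{\rm(i)} Equation {\rm(\ref{eq})} is integrable and $\rho_{-1}\notin\operatorname{Im}D_x$.

{\rm(ii)} The equation has the form {\rm(\ref{sep})} and possesses $x$-independent symmetries of arbitrarily high order. In this case the symmetries in {\rm(a)} can be chosen of the form {\rm(\ref{sep})}.
\end{theorem}

\rem The symmetry of order 3 or 5 in (a) is itself an integrable equation. So in case (ii) the given equation is a symmetry of one of the third or fifth order equations classified in \cite{ms}. For a non-constant separant, Theorem \ref{main} reduces the classification of non-linearizable hierarchies to orders 3 and 5, but it does not produce the lists in these orders.

\rem The equation $u_t=u_7+xu$ has the symmetries $(D^7+x)^ku$. If $G$ is any symmetry of order $m\ge2$, then $G_*$ satisfies (\ref{L}), so it is a series in $(D^7+x)^{1/7}$ with constant coefficients. The differential operator $[D,G_*]$ then has order exactly $m-7$, and thus $m\ge7$. The change $\tilde x=\ln u$, $\tilde u=x$ turns these flows into an $x$-independent hierarchy that starts at order 7, with separant $\tilde u_1^{-7}$. So (b) cannot be omitted from Theorem \ref{main}, and in (ii) both the constant separant and the independence of $x$ are needed.

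\medskip

{\bf Proof of Theorem \ref{main}.} Suppose that $e_{-1}=1$. Write $\la=\la_1$ and $\mu=\la_3$, and let $\res g$ be the restriction of $(\la_2-\sigma(\la_1))\,g$ to $\la_2=\sigma(\la)$. For a normal form $\om$, let $E_\om$ be the restriction of $\om_1\om_2$. Define $X$ and $\chi_\om$ by
\begin{equation}\label{X}
Xf=\res f_{[12]},\qquad \res\om_{[3;12]}=\chi_\om(\la,\mu)\,E_\om\,\om_3 .
\end{equation}
For $\om=\psi$ the index is omitted. We need three properties of these residues.

First, $X$ is a non-zero derivation commuting with $\p$ and $\HH$. We extend it to $\Omega$ by $X(g\,df)=g\,Xf$. Since $\p E=O(1)E$, the equation $Z(X\psi)=A_Z(X\psi)$ shows that $ZE=O(1)E$. Together with (\ref{pZ}) this gives
\begin{equation}\label{E}
\p E_\om=(c+O(\la^{-1}))E_\om,\qquad ZE_\om=(c_Z+O(\la^{-1}))E_\om
\end{equation}
with constants $c$ and $c_Z$.

Second, by (\ref{decay}) the homogeneous components of $\chi_\om$ vanish at $\mu=\infty$. By Lemma \ref{scale}, for $\om=\sum g\,df$ the expansion at $\mu=0$ is
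\begin{equation}\label{Lie}
\chi_\om E_\om\om_3=\sum\big(Xg\;f_{[3]}+g\,\delta(Xf)\big).
\end{equation}

Third, apart from $\la\mu=0$, the series $\chi$ can have poles only on the lines $\mu=\ep\la$ with $\ep^6=1$. Exactly one of $\ep,-\ep$ belongs to $\{-1,\zeta,\zeta^2\}$. Put $\mu_\ep=\tau_\ep(\la)$ or $\mu_\ep=\tau_{-\ep}(\sigma(\la))$ accordingly. Besides $\la_2=-\la_1$, at most one polar line passes through $(1:-1:\ep)$. So Lemmas \ref{poles} and \ref{fusion} show that $(\mu-\mu_\ep)\chi$ is regular along $\mu=\ep\la$. Let
$$
\chi_\ep(\la)=\frac{\mu-\mu_\ep}{\mu}\,\chi\,\Big|_{\mu=\mu_\ep}.
$$

If $e_{-1}=0$, we put $X=0$ and $\chi_\ep=0$. There are two cases:
$$
{\bf A:}\quad\text{some }\chi_\ep\ne0,\qquad\qquad {\bf B:}\quad\text{all }\chi_\ep=0 .
$$
By Lemma \ref{poles}, equations of even order fall into Case B.

Before treating the cases we prove that
\begin{equation}\label{equal}
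\text{if $e_\zeta=1$, then $\chi_\zeta$ and $\chi_{\zeta^2}$ have the same non-zero leading term.}
\end{equation}
Write $\psi_{[1;2]}=\beta(\la_1,\la_2)\psi_1\psi_2$, and for $\ep=\zeta,\zeta^2$ put
$$
N_\ep(\la)=\frac{\mu-\tau_\ep(\la)}{\mu}\,\beta(\la,\mu)\Big|_{\mu=\tau_\ep(\la)} .
$$
Let $N_\zeta=b\la^k+\cdots$ with $b\ne0$. The difference $\beta(\la,\mu)-\beta(\mu,\la)$ is regular for $\la\mu\ne0$. Hence $\tau_{\zeta^2}$ is the inverse series of $\tau_\zeta$, and $N_{\zeta^2}=-b(\zeta^2\la)^k+\cdots$.

The series $\chi_\ep$ is obtained by two restrictions of a series regular at $(1:-1:\ep)$, so the restrictions may be made in either order. For $\psi=\sum g\,df$, only the terms $gf_{[123]}$ of $\psi_{[3;12]}$ survive both. Restrict $\la_3$ first and apply (\ref{fus}) to the indices 1, 3. We find that $(\la_2-\sigma(\la))\,\beta(\nu,\la_2)$ is regular along $\la_2=-\la$, so $\sigma(\la)=\tau_\ep(\nu)$, and that
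$$
\chi_\ep=\sigma(\la)N_\ep(\la)N_\ep(\nu),\qquad \nu=(1+\ep)\la+\cdots .
$$
Since $1+\zeta=-\zeta^2$ and $1+\zeta^2=-\zeta$, both leading terms equal $-b^2(-\zeta^2)^k\la^{2k+1}$. This proves (\ref{equal}).

\medskip

{\bf Case A.} We show that $X$ is a generating series of flows. The residue of the second equation in (\ref{dots}) is
$$
(Z-A_Z)(\chi E\psi_3)=X(A_Z)\psi_3 ,
$$
where $X$ acts on the coefficients of $A_Z$. The right side is regular for $\la\mu\ne0$. So if $\chi_\ep\ne0$, Lemma \ref{wkb} applies to $Y=\chi_\ep E\,\psi_3|_{\mu=\mu_\ep}$ and gives a series $\nu=\ep\la+\cdots$. By (\ref{E}), $p_Z(\nu)-p_Z(\mu_\ep)=O(1)$ for all $Z\in\HH$. If $\nu\ne\mu_\ep$, this difference has degree $m-1+\deg(\nu-\mu_\ep)$ for a flow of order $m$, which is impossible for large $m$. Hence $\nu=\mu_\ep$, and $\chi_\ep E$ is annihilated by $\p$ and $\HH$.

Let $h$ be one of the $\chi_\ep$ of the highest degree. The ratios $\chi_\ep/h=a_\ep+O(\la^{-1})$ have constant coefficients, and not all $a_\ep$ vanish. Write
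$$
X=hE\sum_jK_j\la^{-j}.
$$
The $K_j$ are flows commuting with $\HH$. They also belong to $\HH$. Indeed, $K_j\theta_Z=Z\theta_{K_j}$ by (\ref{laws2}). The degree of the right side is bounded independently of $Z\in\HH$, while the degree of the left side would grow with the order of $Z$ if $\kappa_{K_j}\ne0$. In particular, the $K_j$ commute with each other.

It remains to find their orders. Since $\delta$ commutes with $\p$, and $\p$ is injective on $R_3\psi_3$, we have $\delta(hE)=0$. So (\ref{Lie}) says that the expansion of $\chi/h$ at $\mu=0$ is $\sum_j\theta_{K_j}(\mu)\la^{-j}$. On the other hand, the homogeneous components of
$$
\frac{\chi}{h}-\sum_\ep\frac{\chi_\ep}{h}\,\frac{\mu_\ep}{\mu-\mu_\ep}
$$
are Laurent polynomials vanishing at $\mu=\infty$. They contain only negative powers of $\mu$. Therefore
$$
\sum_jp_{K_j}(\mu)\la^{-j}=-\sum_{k\ge0}\mu^k\sum_\ep\frac{\chi_\ep}{h}\,\mu_\ep^{-k},
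$$
and consequently
$$
p_{K_j}(\mu)=r_j\mu^j+\text{lower terms},\qquad r_j=-\sum_\ep a_\ep\ep^{-j}.
$$

The sequence $r_j$ has period 6 and is not identically zero. By Lemma \ref{poles}, $r_j=0$ for even $j$, so $a_{-\ep}=-a_\ep$. Also $a_\zeta=a_{\zeta^2}$: this follows from (\ref{equal}) if $e_\zeta=1$, and both vanish if $e_\zeta=0$. Thus, for odd $j$,
$$
r_j=-2\big(a_1+a_\zeta(\zeta^j+\zeta^{-j})\big).
$$
If $e_\zeta=0$, these numbers are equal and non-zero. If $e_\zeta=1$, then $r_3=0$ by Lemma \ref{poles}, and hence $r_1=r_5\ne0$. Formula (\ref{back}) now gives statement (a).

\medskip

{\bf Case B.} By (\ref{equal}) we have $e_\zeta=0$. Suppose for a moment that $e_{-1}=1$, and let $\om=Q\psi$ be normal, $Q\in\K[\p]$. Then $\chi_\om E_\om\om_3=Q(\chi E\psi_3)+X(Q)\psi_3$ is regular for $\la\mu\ne0$. So the components of $\chi_\om$ are Laurent polynomials containing only negative powers of $\mu$.

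Call a normal form $\om\in\Omega$ {\it admissible} if, with $M=\K[\p]\om$,
$$
T\om=A\om,\qquad A=\sum_{j=0}^na_j\p^j,\qquad da_j\in M,\qquad d\om\in M\wedge M .
$$
Necessarily $a_n=1$. The form $\psi$ is admissible. For an admissible form write $da_j=\sum_la_{jl}\p^l\om$ and $\om_{[1;2]}=\beta\,\om_1\om_2$. Then
\begin{equation}\label{beta}
(T-A)\om_{[1;2]}=\sum a_{jl}\,\p^j\om_1\,\p^l\om_2 .
\end{equation}
The difference $\om_{[1;2]}-\om_{[2;1]}$ is, up to sign, the value of $d\om$ on the two waves. So it too is a bilinear differential expression in $\om_1,\om_2$. If such an expression has a non-zero coefficient, then after division by $\om_1\om_2$ its leading component is a non-zero polynomial. In particular, $d\om=0$ if $\beta$ is zero or has negative degree.

Let $\beta\ne0$ have leading component $\beta^0$. By (\ref{beta}), $P_n\beta^0$ is the highest homogeneous part of $\sum a_{jl}\la_1^j\la_2^l$. The poles of $\beta^0$ lie on the lines $\la_1\la_2(\la_1+\la_2)=0$, where $P_n$ has at most simple zeros. Hence
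$$
\beta^0=\frac{Q(\la_1,\la_2)}{\la_1\la_2(\la_1+\la_2)}
$$
with a homogeneous polynomial $Q$. By (\ref{decay}), $Q$ has degree at most 1 in $\la_1$. The antisymmetric part of $\beta^0$ is a polynomial, so $Q(0,\la)=Q(\la,0)$. This leaves the following subcases, where $b\in\K$ is non-zero:
\begin{align*}
&{\bf B.1.}\quad \beta^0=\frac{b\,(-\la_2)^k}{\la_1+\la_2},\quad k\ge0;\\
&{\bf B.2.}\quad \beta^0=\frac b{\la_1\la_2}\quad\text{or}\quad \beta^0=\frac b{\la_1\la_2(\la_1+\la_2)};\\
&{\bf B.3.}\quad \beta=0 .
\end{align*}

{\bf Subcase B.1.} We construct an admissible form with a smaller degree of $\beta$. Here $e_{-1}=1$ and $X\om=(b\la^k+\cdots)E_\om$. Put $\phi=e^{cy}b$, with $c$ from (\ref{E}), and define a $\K[\p]$-linear map $\iota:M\to\K$ by $\iota\om=\phi$. Then
\begin{equation}\label{iota}
X\eta=\big(e^{-cy}\iota(\eta)\la^k+O(\la^{k-1})\big)E_\om\qquad\text{for }\eta\in M .
\end{equation}
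Since $X$ commutes with $T$, we have $(T+c_T)\iota=\iota T$. We extend $\iota$ to $M\wedge M$ as an interior product.

The identity $d^2a_j=0$ shows that $\sum_lda_{jl}\wedge\p^l\om\in M\wedge M$, whence $da_{jl}\in M$. As $b$ is a constant multiple of one of the $a_{jl}$, we get $d\phi\in M$.

Identify a form $\eta$ with $\eta_3$. The right side of (\ref{Lie}) equals
$$
\delta(X\om)+\sum(Xg\;df-Xf\;dg).
$$
By (\ref{ext}) and (\ref{iota}), its coefficient at $\la^kE_\om$ is $e^{-cy}(d\phi+\iota\,d\om)$, which belongs to $M$. On the left side of (\ref{Lie}) this coefficient is $O(\mu^{-1})\,\om$. No non-zero element of $M$ has this form, so
\begin{equation}\label{cartan}
d\phi+\iota\,d\om=0 .
\end{equation}
Applying $\iota$ to (\ref{cartan}), we obtain $\iota\,d\phi=0$. Applying $T+c_T-A$, we obtain
$$
0=d(A\phi)-A\,d\phi+\iota\big(d(A\om)-A\,d\om\big)=\sum_j\iota(da_j)\,\p^j\om ,
$$
so $\iota\,da_j=0$ for all $j$.

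Now make the Darboux transformation
$$
\om'=(\p-\ell)\om,\qquad \ell=\p\phi/\phi .
$$
The form $\om'$ is normal, and $M'=\K[\p]\om'$ is the kernel of $\iota$. This kernel is $T$-invariant and contains $d\phi$, $d\ell$ and the $da_j$. Hence $T\om'=A'\om'$, where $A'$ is the quotient in the right division of $(\p-\ell)A$ by $\p-\ell$. The coefficients of $A'$ are differential polynomials in $\ell$ and the $a_j$, so their differentials lie in $M'$. Further, $d\om'=(\p-\ell)d\om-d\ell\wedge\om$ belongs to $M\wedge M$, and by (\ref{cartan})
$$
\iota\,d\om'=-(\p-\ell)d\phi+\phi\,d\ell=-d(\p\phi-\ell\phi)=0 .
$$
Thus $d\om'\in M'\wedge M'$, and $\om'$ is admissible.

We have $\om'_{[1;2]}=(\p-\ell)\om_{[1;2]}-\ell_{[2]}\om_1$. After division by $\om'_1\om'_2$, the first term has degree less than $\deg\beta$, and the second is regular along $\la_1+\la_2=0$. Suppose that $\deg\beta'\ge\deg\beta$. Then the leading component of $\beta'$ has degree at least $-1$ and is regular along this line, contrary to the list B.1--B.3. So $\deg\beta'<\deg\beta$.

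Starting from $\psi$ and repeating this step, we reach B.2 or B.3. By (\ref{iota}), the inclusion $\ker X\subset M$ is preserved at every step.

{\bf Subcase B.2.} We show that this subcase is impossible. Here $k=\deg\beta$ equals $-2$ or $-3$. So $d\om=0$, $\om=dv$, and $Tv$ is a function $U(y,v,\p v,\dots,\p^nv)$. Write $v_{[123]}=\gamma\,\om_1\om_2\om_3$. Taylor's formula gives
$$
(T-A)v_{[123]}=U'''(\om_1,\om_2,\om_3)+\sum_{\rm cyclic}U''(v_{[12]},\om_3),
$$
where $U''$ and $U'''$ are the second and third differentials of $U$. By (\ref{beta}) the leading symbol of $U''$ is $P_n\beta^0$.

Let $l=\max(\deg\gamma,2k)$, and let $\gamma^0$ be the component of $\gamma$ of degree $l$. The term with $U'''$ has degree at most $n+l$, since the other terms do. Its component of degree $n+l$ is therefore a polynomial. Hence
\begin{equation}\label{gamma}
P_n(\la_1,\la_2,\la_3)\,\gamma^0=\text{polynomial}+\sum_{\rm cyclic}(P_n\beta^0)(\la_1+\la_2,\la_3)\,\beta^0(\la_1,\la_2),
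\end{equation}
where the sum is absent if $l>2k$. Put $\Delta=(\la_1+\la_2)(\la_1+\la_3)(\la_2+\la_3)$. No $\la_i$ divides $P_n(\la_1,\la_2,\la_3)$, so (\ref{gamma}) and Lemma \ref{poles} give
$$
\gamma^0=\frac Q\Delta\quad(l>2k),\qquad\qquad \gamma^0=\frac Q{\la_1\la_2\la_3\,\Delta}\quad(l=2k)
$$
with a symmetric homogeneous polynomial $Q$. Moreover,
\begin{equation}\label{zero}
Q(1,-1,1)=0 .
\end{equation}
If $e_{-1}=1$, this holds because $\chi_\om$ has no pole at $\mu=\la$. If $e_{-1}=0$, it holds because $\Delta$ divides $Q$.

Let $l>2k$. Then $Q\ne0$, and by (\ref{decay}) $Q$ has degree at most 1 in each variable. So it is proportional to $1$ or to an elementary symmetric polynomial. None of these satisfies (\ref{zero}).

Let $l=2k$. The residue of (\ref{gamma}) at $\la_3=0$ gives
$$
Q(\la_1,\la_2,0)=b\,\la_1^2\la_2^2(\la_1+\la_2)\big(\la_1^{k+1}+\la_2^{k+1}\big)\beta^0(\la_1,\la_2).
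$$
For $k=-3$ the right side is $b^2(\la_1/\la_2+\la_2/\la_1)$, which is not a polynomial. For $k=-2$ it is $b^2(\la_1+\la_2)^2$. Then $Q=b^2(\la_1+\la_2+\la_3)^2$, contrary to (\ref{zero}).

{\bf Subcase B.3.} Again $\om=dv$, and $dv\ne0$. By (\ref{beta}) all $a_{jl}$ vanish, so the $a_j$ depend on $y$ only. From $d(Tv-Av)=0$ we obtain (\ref{lin}). This is statement (b), and the proof is complete. $\square$

\medskip

\rem By Lemma \ref{free}, the functions $y,v,\p v,\dots$ in (b) are independent, and finitely many further functions complete them to a coordinate system. Thus the linearizing substitution loses only finitely many integration constants.

\medskip

{\bf Proof of Theorem \ref{conj}.} In case (i) $y$ is a new variable. In case (ii) we take $y=x$. In both cases $Z_1=\p-\p/\p y$ belongs to $\HH$. If a flow $K$ in (\ref{back}) commutes with $Z_1$, then in case (ii) $G$ does not depend on $x$, and after multiplication by a constant it has the form (\ref{sep}). This settles Case A.

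In Case B, take the function $v$ constructed above. We shall lift suitable linear flows of $v$ to $\K$. We have $v_{[12]}=0$, and therefore $M=\K[\p]\,dv$ coincides with $\ker X$. Observe that
\begin{equation}\label{affine}
f_{[12]}=0\quad\Longrightarrow\quad f=Sv+a,
\end{equation}
where the function $a$ and the coefficients of the differential operator $S$ depend on $y$ only. Indeed, $df\in\ker X$, so $df=S\,dv$. Then $0=f_{[12]}=S_{[2]}v_{[1]}$ shows that the coefficients of $S$ have zero differentials.

In this proof $A_Z$ refers to the form $dv$. By (\ref{affine}), $Zv=A_Zv+g_Z(y)$ for all $Z\in\HH$. The operator $A_{Z_1}$ is monic of first order. So after a change $v\to\alpha_1(y)v+\alpha_2(y)$ we have $\p v/\p y=0$, that is, $Z_1v=\p v$.

Let $\HH_0$ consist of the flows in $\HH$ that commute with $Z_1$. It contains $T$, $Z_1$ and, if $w$ is a new variable, $\p/\p w$. For $Z\in\HH_0$ the function $g_Z$ and the coefficients of $A_Z=A_Z(\p)$ are constant. In particular $\p$ commutes with $A_T$, so it is a formal symmetry. Hence $\p\,dv=\xi(\la)\,dv$, where $\xi=\la+\cdots$ has constant coefficients.

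If $M=\Omega$, the formulas $K_kv=\p^kv$ define the required flows. Let $M\ne\Omega$, so that $X\ne0$. Put $\xi'=\xi(\sigma(\la))$, and let $E'$ be the restriction of $v_{[1]}v_{[2]}$ to $\la_2=\sigma(\la)$. Since $\xi+\xi'=O(1)$, we can write
$$
X=e^{-(\xi+\xi')y}E'\sum_jX_j\la^{-j},
$$
where the $X_j$ are flows with common kernel $M$. The space $V$ of all flows vanishing on $M$ has dimension at most $\dim_\K\Omega/M<\infty$ over $\CC$. Hence the $X_j$ span $V$, and a basis of $V$ is a $\K$-basis of the dual of $\Omega/M$.

For $Z\in\HH_0$ the map $[\,\cdot\,,Z]$ preserves $V$. As $X$ commutes with $Z$, the series $\sum X_j\la^{-j}$ is an eigenvector of this map with eigenvalue $A_Z(\xi)+A_Z(\xi')$. An eigenvalue of a complex matrix is a complex number, which we denote by $s_Z$. So $[\,\cdot\,,Z]$ is multiplication by $s_Z$ on $V$. With $s=s_{Z_1}=\xi+\xi'$ we get
\begin{equation}\label{odd}
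A_Z(\p)+A_Z(s-\p)=s_Z .
\end{equation}

Let $\eta$ run over a set of forms dual to a basis of $V$. Then $\p\eta\in M$. Subtracting an element of $M$ from $\eta$, we may assume that
$$
\p\eta=e^{-sy}f\,dv,\qquad f\in\K .
$$
Also $Z\eta=s_Z\eta+Q_Z\,dv$ for some differential operator $Q_Z$. Applying $\p$, we get the operator identity
$$
e^{-sy}\big(Z(f)-s_Zf+fA_Z\big)=\p\circ Q_Z .
$$
Integration by parts and (\ref{odd}) give $Zf=A_Zf$, and show that the coefficients of $e^{sy}Q_Z$ are constant linear combinations of $f,\p f,\dots$ For $Z=T$ we obtain $(T-A_T)f_{[12]}=0$, so $f=Sv+a$ by (\ref{affine}). For $Z=Z_1$ we see that $a$ and the coefficients of $S$ are constant.

The operator $\Gamma=e^{-sy}S$ is self-adjoint. To see this, consider the map $Q\psi\wedge Q'\psi\mapsto Q^+Q'-Q'^+Q$ on $\Omega\wedge\Omega$, where $^+$ denotes the adjoint. It vanishes on $\p(\Omega\wedge\Omega)$, and in particular on $\p\,d\eta=\Gamma dv\wedge dv$. Thus $v_*^+(\Gamma^+-\Gamma)v_*=0$.

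For odd $k\ge3$ put
$$
B=\p\,(\p-s)(\p-s/2)^{k-2}.
$$
Since $B(s-\p)=-B(\p)$, the operator $\Gamma B$ is skew-adjoint. Hence $e^{-sy}f\,Bv=\p h_\eta$, where
$$
h_\eta=(\text{a quadratic form in }v,\p v,\dots)+a\,e^{-sy}\,\p(\p-s/2)^{k-2}v .
$$
Therefore the formulas $K_kv=Bv$ and $\eta(K_k)=h_\eta$ define a flow.

Let $Z\in\HH_0$. Then $[Z,K_k]v=Bg_Z=0$, so $[Z,K_k]\in V$, and
$$
\eta([Z,K_k])=Zh_\eta-s_Zh_\eta-Q_ZBv
$$
is a constant. The right side is a polynomial in $v,\p v,\dots$ with no term free of these variables, because the linear part of $h_\eta$ annihilates the constant $g_Z$. Hence $[Z,K_k]=0$.

Finally, $K_k$ commutes with $\la$, since $B$ and $\xi$ have constant coefficients. So $K_k$ is a flow of order $k$ in $\HH_0$, and the flows $K_3,K_5,\dots$ commute with each other. By (\ref{back}) they give symmetries of all odd orders $k\ge3$. $\square$

\end{document}
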